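# Boundary regularity and boundary blow-up for systems of stochastic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of scalar parabolic SPDEs with gradient noise and Dirichlet boundary conditions are Hölder continuous up to the boundary. This was shown by Krylov and Gerencsér, whose proofs rely on the maximum principle. We determine when it remains true for systems. A strongly parabolic system is regular at the boundary for every transport noise if and only if its symbol in the normal direction has real eigenvalues. If one eigenvalue is not real, strong noise makes solutions with smooth, compactly supported data unbounded at the boundary.

We also show that the Navier–Stokes equations are on the regular side. For any continuous transport noise, which may be large and may cross the wall, solutions in the Serrin class are Hölder continuous up to a no-slip boundary. In two dimensions this covers all solutions.

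## 1 Introduction

We consider systems for an $\mathbb R^m$-valued function $u$,
$$
\begin{aligned}
du&=D_i\big(A^{ij}D_ju+\tfrac12\sigma^{ik}\sigma^{jk}D_ju+F^i\big)\,dt+(\sigma^{ik}D_iu+g^k)\,dW^k&&\text{on }\mathbb R_+\times G,\\
u&=0\ \text{ on }\mathbb R_+\times\partial G,\qquad u_0=\psi\ \text{ on }G,
\end{aligned}\tag{1.1}
$$
with summation over repeated indices. The $A^{ij}$ are matrices and the $\sigma^{ik}$ are scalars. For divergence-free $\sigma$ and $g=0$, this is the Itô form of a system with Stratonovich transport noise.

For $m=1$, the variational theory [KR81] and the weighted $L_p$-theory [KL98, KL99, Kim04] give solutions, but not their continuity at the boundary. Krylov showed that the boundary Hölder exponent can be arbitrarily small [Kry03a], and that it is positive for constant coefficients in one dimension [Kry03b]. Gerencsér [Ger19] proved positivity for semilinear equations on $C^1$ domains. Higher regularity is available under a compatibility condition on the noise [Du26], or for the Neumann problem [KRy26].

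For systems there is an $L_2$-theory on domains [KLe13] and a Hölder theory in the whole space [DLZ20]. The proofs in [Kry03b, Ger19] bound the probability that a diffusion survives a randomly moving boundary, and systems have no such representation. To our knowledge it was not known whether their solutions are even bounded. In general they are not, as the following special case of our results shows.

**Theorem 1.1.** *Let $\operatorname{Re}\lambda>0$, and consider the complex heat equation*
$$du=\lambda D^2u\,dt+s\,Du\circ dW\quad\text{on }(0,1)$$
*with zero boundary data. If $\lambda$ is real or $|s|$ is small, solutions are Hölder continuous up to the boundary at positive times. If $\lambda$ is not real and $|s|$ is large, there is an initial condition in $C_c^\infty(0,1)$ whose solution is unbounded with probability at least $1/2$.*

The $L_2$ norm decreases along every path here, and on the whole line a translation removes the noise. The blow-up is therefore caused by the boundary. In the translated frame the boundary moves like $sW$. Whenever it retreats from a maximum it leaves a jump behind, and a complex heat kernel smooths a jump with an overshoot. The boundary later cuts through this overshoot and retreats again, on a smaller scale, and the overshoots multiply.

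Our main result is that non-real eigenvalues are the only obstruction, for all systems (1.1) on smooth domains; see Corollary 2.5.

We also treat the Navier–Stokes equations. With transport noise, their regularity theory is well developed on the torus [AV24] and under Navier boundary conditions [Goo23]. The no-slip condition is a recognised obstacle [Goo24]. For small noise in convex polygons, [LZ25] gains a fraction of a derivative over the energy space. Theorem 2.6 gives Hölder continuity up to the wall, with no smallness, tangency or differentiability assumption on the noise.

The results are stated in Section 2. Section 3 treats two model problems, and Sections 4–6 prove the three theorems in turn.

## 2 Formulation

Fix $T>0$ and a filtered probability space, satisfying the usual conditions, with independent Wiener processes $W^k$, $k\ge1$. Let $G\subset\mathbb R^d$ be a bounded $C^1$ domain with unit normal $n$, and let $Q_t=(0,t)\times G$. We write $x=(x',x_d)$ and $\mathbb R^d_+=\{x_d>0\}$. The distance to the boundary of the domain at hand is $\rho$. The norm and inner product of $L_2$ are $\|\cdot\|$ and $(\cdot,\cdot)$.

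Let $L_{p,\gamma}=L_p(\rho^\gamma dx)$. Let $\mathbb L_{p,\gamma}$ be the space of predictable elements of $L_p(\Omega\times\mathbb R_+;L_{p,\gamma})$, with norm $\|\cdot\|_{p,\gamma}$, and set $\mathbb L_2=\mathbb L_{2,0}$. The free terms are predictable, $g$ is $\ell_2$-valued, and we write $h=(F,g)$. Constants $N$ may change from line to line.

**Definition 2.1.** A solution of (1.1) is a continuous adapted $L_2$-valued process, almost surely in $L_2(0,T;H^1_0)$, that satisfies (1.1) in the weak sense.

**Assumption 2.2.** The functions $A^{ij}:\bar G\to\mathbb R^{m\times m}$ and $\sigma^i:\bar G\to\ell_2$ are nonrandom, continuous and bounded by $K\ge1$. For some $\kappa\in(0,1]$,
$$\langle A^{ij}\xi_j,\xi_i\rangle\ge\kappa\sum_i|\xi_i|^2\qquad\text{for all }\xi_1,\dots,\xi_d\in\mathbb R^m.$$

Under this assumption, square integrable data give a unique solution [KR81]. On $\partial G$ set
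$$A_n=A^{ij}n_in_j,\qquad\sigma_n=\sigma^in_i.$$

**Theorem 2.3.** *Let Assumption 2.2 hold. There are $\varepsilon_0>0$ and $p<\infty$, depending only on $d,m,\kappa,K$, with the following property. Suppose that $A_n(x)$ has only real eigenvalues at each $x\in\partial G$ where $|\sigma_n(x)|>\varepsilon_0$. Then, for $\alpha=1/(8p)$ and any $T_0\in(0,T)$,*
$$\mathbb E\|u\|^p_{C^\alpha([T_0,T]\times\bar G)}\le N\,\mathbb E\big(\|\psi\|+\|h\|_{L_{2d+4}(Q_T)}\big)^p,$$
*with $N$ independent of the data. When the right-hand side is finite, $u$ vanishes on $[T_0,T]\times\partial G$. One can take $p\le e^{c_0/\kappa}$ with $c_0=c_0(d,m,K)$.*

**Theorem 2.4.** *Let $G$ and $A$ be smooth, let Assumption 2.2 hold, and let $h=0$. Suppose that $A_n(x_0)$ has a non-real eigenvalue at some $x_0\in\partial G$. Let $Z$ be a smooth vector field on $\bar G$ that is not tangent to $\partial G$ at $x_0$. Take $\sigma^{i1}=sZ^i$ and $\sigma^{ik}=0$ for $k>1$.*

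*For every sufficiently large $s$ there is a $\theta>0$ such that the event*
$$\rho(x_j)^\theta\,|u_{t_j}(x_j)|\to\infty\quad\text{for some }t_j\uparrow t_*\in(0,T)\text{ and }x_j\to x_0$$

*(a) has probability at least $1/2$ for some $\psi\in C_c^\infty(G)$;*

*(b) has probability one for every $\psi\in C^\infty(\bar G)$ with $\psi(x_0)$ outside a certain proper subspace of $\mathbb R^m$.*

The two theorems combine into a criterion.

**Corollary 2.5.** *Let $G$ and $A$ be smooth, let Assumption 2.2 hold, and let $h=0$. The following are equivalent.*

1. *$A_n(x)$ has only real eigenvalues for every $x\in\partial G$.*
2. *For all smooth $\sigma$, all $\psi\in C_c^\infty(G)$ and all $T_0>0$, the solution is almost surely Hölder continuous on $[T_0,T]\times\bar G$.*
3. *For all such $\sigma,\psi,T_0$, the solution is almost surely bounded on $[T_0,T]\times G$.*

Condition 1 holds for all symmetric systems, such as the Lamé system. Theorem 1.1 is the case $d=1$, $m=2$.

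Now let $d\ge2$. Let $\mathbb V$ be the space of divergence-free fields in $H^1_0$, and let $\Pi$ be the Leray projection. The Navier–Stokes equations with viscosity $\kappa$ and transport noise read
$$du=\Pi D_i\big(\kappa D_iu+\tfrac12\sigma^{ik}\Pi(\sigma^{jk}D_ju)-u^iu\big)\,dt+\Pi(\sigma^{ik}D_iu)\,dW^k.\tag{2.1}$$
For divergence-free $\sigma$ this is the Itô form of the Stratonovich equation. Solutions on $[0,\tau]$, for a stopping time $\tau\le T$, are defined as above, with $\mathbb V$ in place of $H_0^1$ and with divergence-free test functions.

**Theorem 2.6.** *Let $G$ be of class $C^2$, and let $\sigma$ be as in Assumption 2.2. There is an $\alpha=\alpha(d,\kappa,K)>0$ with the following property. If a solution of (2.1) on $[0,\tau]$ belongs to $L_{d+2}(Q_\tau)$ almost surely, then almost surely, for all $T_0\in(0,\tau)$, it belongs to $C^\alpha([T_0,\tau]\times\bar G)$ and vanishes on $[T_0,\tau]\times\partial G$.*

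For $d=2$ every solution lies in $L_4$ by Ladyzhenskaya's inequality, so the theorem applies to the global weak solutions described in [FL23]. For $d\ge3$ such solutions exist at least locally in time; see Remark 6.5.

**Remark 2.7.** Krylov's example [Kry03a] is also a shear flow solution of (2.1) in a half space, so a bound of the form $\alpha\ge e^{-c_0/\kappa}$ is the natural one. We do not determine the optimal exponents, nor the noise intensity at which blow-up begins. Unlike [Ger19], we take the coefficients to be nonrandom and independent of time.

## 3 Two model problems

Let $a$ be a constant symmetric matrix and let $\sigma$ be constant, with $|a|,|\sigma|\le K$ and $\bar a:=a-\frac12\sigma\sigma^*\ge\kappa I$. Let $v$ solve the scalar equation
$$dv=D_i(a^{ij}D_jv+F^i)\,dt+(\sigma^{ik}D_iv+g^k)\,dW^k\quad\text{in }\mathbb R^d_+\tag{3.1}$$
with zero initial and boundary data. We need the estimate
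$$\|v/\rho\|_{p,\gamma}+\|\nabla v\|_{p,\gamma}\le N\|h\|_{p,\gamma}\qquad\text{for all }h\in\mathbb L_2\cap\mathbb L_{p,\gamma}.\tag{3.2}$$

By Krylov and Lototsky [KL98, KL99], it holds for $p\ge2$ in two cases:

- $\gamma=p-2$;
- $a=I$, $\sigma=0$ and $-1<\gamma<p-1$.

In these cases a term $f\,dt$ may be added to (3.1), at the cost of $N\|\rho f\|_{p,\gamma}$. Their solution is the variational one: run the method of continuity in the intersection of the two solution spaces, starting from the heat equation.

Continuity at the boundary requires a smaller $\gamma$. We obtain it from the closed equation for $p$-point correlations, a device familiar from the theory of passive scalars.

**Lemma 3.1.** *For every $\beta\ge3$ there is an even integer $p\ge2\beta$, with $p\le e^{c_0(\beta,K)/\kappa}$, such that (3.2) holds for $\gamma=p-\beta$, uniformly in $a$ and $\sigma$.*

*Proof. Step 1.* Let $w,w^1,\dots,w^p$ be independent Brownian motions. For $0<y\le1/2$ put
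$$Y^l_t=y+|\sigma^d|w_t+(2\bar a^{dd})^{1/2}w^l_t .$$
Let $\pi(y)$ be the probability that some $Y^l$ reaches $1$ before any of them reaches $0$. We claim that $\pi(y)\le Ny^\beta$ for a suitable $p$.

The probability that some $Y^l$ reaches $1$ before time $y$ is at most $2pe^{-1/(16Ky)}$. It remains to bound the probability that all $Y^l$ are positive at the times $t_j=4^jy^2$, where $0\le j\le J=\lfloor\log_4(1/y)\rfloor$. On this event the vectors $t_j^{-1/2}(w,w^1,\dots,w^p)_{t_j}$ all lie in
$$\Sigma=\{z:\ |\sigma^d|z_0+(2\bar a^{dd})^{1/2}z_l>-1\text{ for }l=1,\dots,p\}.$$
With $\mathcal N$ a standard normal variable and any $R>0$, the Gaussian measure of $\Sigma$ satisfies
$$|\Sigma|\le P(K\mathcal N>R)+P(\sqrt{2\kappa}\,\mathcal N>-1-R)^p.$$
Choose first $R$, and then $p$ of the stated size, so that $|\Sigma|\le4^{-4\beta}$.

The vectors form a stationary Ornstein–Uhlenbeck chain with correlation $1/2$. By hypercontractivity [Nel73], its transition operator $\mathsf P$ is a contraction from $L_2$ to $L_5$. Hölder's inequality gives $\|1_\Sigma\mathsf P\|_{L_2\to L_2}\le|\Sigma|^{3/10}\le4^{-\beta}$. The probability in question is therefore at most $4^{-\beta J}\le(4y)^\beta$.

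*Step 2.* Suppose that $h$ is supported in $\{1\le x_d\le2\}$, and set
$$m(y)=\mathbb E\int_0^\infty\!\!\int|v_t(x',y)|^p\,dx'\,dt.$$
Write $v(x',y)=\int_0^yD_dv$, and use Hölder's inequality and (3.2) with $\gamma=p-2$. This gives $m(y)\le Ny\|h\|_{p,0}^p$.

For $\delta>0$ and points $x^1,\dots,x^p$ in the strip $S=\{0<x_d<1\}$, define
$$\mathcal M(x^1,\dots,x^p)=\mathbb E\int_0^\infty e^{-\delta t}\int_{\mathbb R^{d-1}}\prod_lv_t\big(x^l+(z,0)\big)\,dz\,dt .$$
The map $y\mapsto v(\cdot,y)$ is continuous into $L_p(\Omega\times\mathbb R_+\times\mathbb R^{d-1})$. So $\mathcal M$ is continuous on $\bar S^p$, and $|\mathcal M|\le\prod_lm(x_d^l)^{1/p}$.

Apply Itô's formula to $\prod_l(v_t,\varphi_l)$ with $\varphi_l\in C_c^\infty(S)$. Each factor has a finite maximal $p$-th moment on bounded time intervals, so the stochastic integrals have mean zero. We obtain $\mathcal L\mathcal M=\delta\mathcal M$ in $S^p$, where
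$$\mathcal L=\sum_la^{ij}D_{x^l_i}D_{x^l_j}+\sum_{l<l'}\sigma^{ik}\sigma^{jk}D_{x^l_i}D_{x^{l'}_j}.$$
This operator is elliptic. It generates $p$ correlated Brownian motions whose last coordinates, when all start at height $y$, have the law of $(Y^l)$. The function $\mathcal M$ is bounded and vanishes when some $x^l_d=0$. The Feynman–Kac formula therefore gives $\mathcal M(x,\dots,x)\le N\pi(x_d)\|h\|^p_{p,0}$. Since $p$ is even, letting $\delta\downarrow0$ yields
$$m(y)\le Ny^\beta\|h\|_{p,0}^p,\qquad y\le1/2.\tag{3.3}$$

*Step 3.* Let $1_j$ be the indicator of $\{2^j\le x_d<2^{j+1}\}$, and let $v_j$ be the solution with data $1_jh$. By density we may assume that only finitely many $1_jh$ are nonzero. For $\gamma=p-\beta$,
$$\|1_lv_j/\rho\|_{p,\gamma}\le N2^{-|l-j|/p}\|1_jh\|_{p,\gamma}.$$
By scaling it suffices to check this for $j=0$. For $l\ge-1$ it follows from (3.2) with weight $p-2$, and for $l<-1$ from (3.3). Young's inequality for sequences now bounds $\|v/\rho\|_{p,\gamma}$.

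Finally, take $\zeta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$, and apply the estimate with weight $p-2$ to $\zeta(2^{-l}x_d)v$. This bounds $1_l\nabla v$ by $v/\rho$ and $h$ on the neighbouring layers. Summing over $l$ finishes the proof. ∎

**Lemma 3.2.** *Let $d=1$, and replace $a$ in (3.1) by $B+\frac12|\sigma|^2I$. Here $B$ is an $m\times m$ matrix with $|B|\le K$ and $\langle B\xi,\xi\rangle\ge\kappa|\xi|^2$. For each $\beta\ge3$ there are $p$, as in Lemma 3.1, and $\varepsilon_0>0$ such that (3.2) holds with $\gamma=p-\beta$ whenever $B$ has real eigenvalues or $|\sigma|\le\varepsilon_0$.*

*Proof.* If the eigenvalues are real, an orthogonal change of basis makes $B$ triangular, with diagonal entries in $[\kappa,K]$. Apply Lemma 3.1 to one component after another, including the gradients already estimated in $F$.

For general $B$, first let $\sigma=0$. Subtracting the solution of $dv=D^2v\,dt+g^kdW^k$ reduces the problem to $g=0$. After odd reflection, $F\mapsto Dv$ is the parabolic Calderón–Zygmund operator with symbol $-\xi^2(i\tau+B\xi^2)^{-1}$. It is bounded for the Muckenhoupt weight $|x|^\gamma$, and Hardy's inequality then bounds $v/\rho$. Small $\sigma$ is handled by a Neumann series in $\mathbb L_2\cap\mathbb L_{p,\gamma}$. ∎

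## 4 Proof of Theorem 2.3

We freeze coefficients in norms with values in $L_p(\Omega)$, an idea used in the whole space in [DL19, DLZ20].

Take $p$ and $\varepsilon_0$ from Lemma 3.2 with $\beta=d+6$. We adjust $\kappa$, $K$ and $\varepsilon_0$ by fixed factors to allow for flattening the boundary. For a space-time set $S$ write $|f|_S=\|f\|_{L_p(\Omega;L_2(S))}$. Let $\mathcal D^p$ be the expectation on the right-hand side in the theorem.

### 4.1 Energy estimates

If $\sigma$ is constant, then $(\sigma^{ik}D_iu,u)=0$ for $u\in H_0^1$. Itô's formula and the Burkholder–Davis–Gundy (BDG) inequality then give, on any cylinder $S$ with zero initial and boundary data,
$$\big\|\sup_t\|u_t\|\big\|_{L_p(\Omega)}+|\nabla u|_S\le N(p,\kappa,K)\,|h|_S.\tag{4.1}$$
On time intervals of length at most one, a term $f\,dt$ costs an additional $N|f|_S$.

A continuous $\sigma$ is a uniform limit of smooth fields. So for every $\varepsilon>0$,
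$$|(\sigma^iD_iu,u)|_{\ell_2}\le\varepsilon\|\nabla u\|\|u\|+N_\varepsilon\|u\|^2 .$$
The same argument and Gronwall's lemma give $|\nabla u|_{Q_T}\le N\mathcal D$ for the solution of (1.1).

### 4.2 Constant coefficients

Shift the time origin, and let $C_r=(-r^2,0]\times(-r,r)^d$ and $C_r^+=C_r\cap\{x_d>0\}$. Put $\nu=(d+3)/p\le1/2$.

**Lemma 4.1.** *Let $w$ solve the system in $C_1$, with constant coefficients and $h=0$. Then*
$$|\nabla w|_{C_r}\le Nr^{d/2+\nu}|\nabla w|_{C_1},\qquad r\le1.$$
*The same holds with $C^+$ in place of $C$, provided that $w=0$ on $\{x_d=0\}$ and $(A^{dd},\sigma^d)$ satisfies the hypothesis of Lemma 3.2.*

*Proof.* If $\zeta$ is a cutoff function, then $\zeta w$ solves the system with free terms bounded by $N|w|$. So (4.1) gives Caccioppoli's inequality.

In the interior case it applies, through difference quotients, to all spatial derivatives of $w$. Sobolev embedding then gives
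$$\big\|\sup_{C_{1/2}}|w|\big\|_{L_p(\Omega)}\le N|w|_{C_1}.\tag{4.2}$$
Applying this to $\nabla w$ proves the first claim.

In the boundary case, normalise $|\nabla w|_{C_1^+}=1$, so that $|w|_{C_1^+}\le N$. Caccioppoli's inequality applies to every tangential derivative $w'$ of $w$. With Sobolev embedding in $x'$, it gives
$$\Big\|\sup_{t,x'}\|w'_t(x',\cdot)\|_{L_2(0,3/4)}\Big\|_{L_p(\Omega)}\le N,$$
where the supremum is taken within $C^+_{3/4}$. Rescaling (4.2) to a cylinder of size $x_d/8$, we get
$$\|w'_t(x)\|_{L_p(\Omega)}\le Nx_d^{-1/2}\quad\text{in }C^+_{1/2}.\tag{4.3}$$

Fix $x'$, and multiply $w(\cdot,x',\cdot)$ by a cutoff in $(t,x_d)$ that is supported in $C_{1/2}$ and equals $1$ on $C_{1/4}$. The product solves the one-dimensional system of Lemma 3.2, with $B=A^{dd}$ and noise coefficient $\sigma^d$. Its free terms are of the form $(D_dF+f)\,dt+g^kdW^k$, where $F,f,g$ are bounded by tangential derivatives of $w$ of order at most two.

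Absorb $f$ into $F$ by writing $f=-D_d\int_{x_d}^\infty f$. By (4.3) and $\gamma=p-\beta\ge p/2$, the free terms are bounded in $\mathbb L_{p,\gamma}$. Hence, uniformly in $x'$,
$$\mathbb E\int_{-1/16}^0\int_0^{1/4}|w|^px_d^{-\beta}\,dx_d\,dt\le N.$$
Hölder's inequality gives $|w|_{C^+_{2r}}\le Nr^{(d+2)/2+(\beta-3)/p}$ for $r\le1/8$. One more use of Caccioppoli's inequality proves the claim. ∎

### 4.3 Conclusion

Flatten the boundary locally by a map $x\mapsto(x',x_d-\varphi(x'))$ with $|\nabla\varphi|\le1$. This preserves the form of (1.1) and the continuity of the coefficients. On the boundary, the new $A^{dd}$ and $\pm\sigma^d$ are comparable positive multiples of $A_n$ and $\sigma_n$.

Consider small cylinders with top time in $[T_0/2,T]$. They are either half cylinders centred on the boundary, or full cylinders inside the domain. Let $\Phi(r)$ be the norm $|\nabla u|$ over such a cylinder of size $r$.

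On the cylinder of size $R$, write $u=w+v$. Here $v$ has zero initial and boundary data and solves the system with coefficients frozen at the centre. Its free terms are $h$ together with the coefficient errors applied to $\nabla u$. Then $w$ is as in Lemma 4.1. The free terms satisfy $|h|\le NR^{(d+1)/2}\mathcal D$, so (4.1) gives
$$\Phi(r)\le N\big((r/R)^{d/2+\nu}+\omega(R)\big)\Phi(R)+NR^{(d+1)/2}\mathcal D,\qquad r\le R,$$
where $\omega$ is the modulus of continuity of the coefficients.

Let $\nu'=(d+\frac52)/p<\nu$. Apply the standard iteration lemma [Gia83, Ch. III, Lemma 2.1] first to half cylinders. Then apply it to full cylinders, starting from their distance to the boundary. Extending $u$ by zero, we obtain
$$|\nabla u|_C\le N\mathcal D\,r^{d/2+\nu'}$$
for every small cylinder $C$ of size $r$ in the relevant time range.

This implies
$$\mathbb E\Big(\frac1{|C|}\int_C|u-(u)_C|\Big)^p\le N\mathcal D^pr^{\nu'p},\tag{4.4}$$
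where $(u)_C$ is the mean over $C$. To see this, distinguish two cases.

- If the base of $C$ is not contained in $G$, then $u$ vanishes on a fixed fraction of the doubled base, and Poincaré's inequality applies.
- Otherwise, let $\phi_r$ be a smooth bump of mass one in the base. By the equation and the BDG inequality, the oscillation in time of $(u_t,\phi_r)$ has $L_p(\Omega)$ norm at most $Nr^{-d/2}(|\nabla u|_C+|h|_C)$. Poincaré's inequality in space then gives (4.4).

For each dyadic $r$, choose $Nr^{-d-2}$ cylinders of size $r$ such that every cylinder of size $r/4$ lies in one of them. Since $\nu'p=d+\frac52$, we can multiply (4.4) by $r^{-1/4}$ and sum over all these cylinders and scales. Campanato's criterion, applied for each $\omega$, shows that the zero extension of $u$ is Hölder continuous, with exponent $1/(4p)$ in space and $1/(8p)$ in time, and with the claimed moment bound. ∎

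## 5 Proof of Theorem 2.4

### 5.1 Reduction to one dimension

Let $Z_1,\dots,Z_k$ be smooth vector fields tangent to $\partial G$. Then
$$Z_1\cdots Z_ku\in L_2\big(\Omega;C([0,T];L_2)\cap L_2(0,T;H_0^1)\big),\tag{5.1}$$
and its norm is bounded by the $L_2$ norms of finitely many such derivatives of $\psi$.

Indeed, composition with the flow of a tangent field preserves $H_0^1$ and changes the coefficients smoothly. The difference quotients of $u$ along the flow thus solve the system with free terms controlled by $\nabla u$. The energy estimate gives the case $k=1$, and induction gives the rest. In particular, $u$ is continuous on $[0,T]\times G$.

Choose coordinates in $(-1,1)^d$ in which $x_0=0$, $G=\{x_d>0\}$ and $Z=\pm D_d$. Changing the sign of $W^1$ if necessary, the system becomes
$$du=\big(\tilde A^{ij}D_iD_ju+\tfrac12s^2D_d^2u+\tilde B^iD_iu\big)\,dt+sD_du\,dW^1 .$$
The coefficients are smooth, $\tilde A$ does not depend on $s$, and $\tilde A^{dd}(0)$ is a positive multiple of $A_n(x_0)$. Choose $e\in\mathbb C^m\setminus\{0\}$ with $e^*\tilde A^{dd}(0)=\lambda e^*$ and $\lambda\notin\mathbb R$. Ellipticity gives $\operatorname{Re}\lambda>0$.

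Put $b=sW^1$ and $\tau=T\wedge\inf\{t:|b_t|=1/4\}$. Take $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For $t\le\tau$ and $x\in\mathbb R$ define
$$V_t(x)=\chi(x)\,e^*u_t(0,x-b_t)\quad\text{if }x>b_t,\qquad V_t(x)=0\quad\text{otherwise}.$$
The Itô–Wentzell formula [Kry11] gives
$$\partial_tV=\lambda V_{xx}+F_x\quad\text{in }\{x>b_t\},\qquad\Xi:=\sup_{t\le\tau}\|F_t\|<\infty.\tag{5.2}$$

Here is why $F$ has this bound. Since $\tilde A^{dd}(0,x_d)-\tilde A^{dd}(0)=O(x_d)$, the remaining terms have the form $F_x+f$. Both $F$ and $f$ are smooth multiples of $u$, of $x_dD_du$ and of tangential derivatives of $u$, evaluated at $x'=0$. Absorb $f$ into $F$ by integration, as before. Then (5.1) and Sobolev embedding in $x'$ bound $\mathbb E\,\Xi^2$ by finitely many tangential-field derivatives of $\psi$.

Almost surely, for all Lipschitz functions $\phi$ and all $t_1\le t_2\le\tau$,
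$$\|\phi V_{t_2}\|^2\le\|\phi V_{t_1}\|^2+N(\lambda)\int_{t_1}^{t_2}\big(\|\phi'V\|^2+\|\phi F\|^2\big)\,dt.\tag{5.3}$$
For smooth $\phi$, apply Itô's formula to the squared $L_2(0,\infty)$ norm of $y\mapsto(\phi V_t)(y+b_t)$. This process has values in $H^1_0$ and noise operator $sD_y$. So the martingale term vanishes and the terms containing $s^2$ cancel. What remains is
$$\tfrac d{dt}\|\phi V\|^2=-2\operatorname{Re}\int(\lambda V_x+F)\,(\phi^2\bar V)_x\,dx,$$
and Young's inequality gives (5.3). Approximation from a countable family extends it to all Lipschitz $\phi$.

### 5.2 The overshoot

This subsection is deterministic. Let
$$\Gamma_t(x)=(4\pi\lambda t)^{-1/2}e^{-x^2/(4\lambda t)},\qquad M=\|\Gamma_t\|_{L_1},\qquad\mathsf E=\Gamma_1*1_{(0,\infty)}.$$
As $x\to\infty$,
$$1-\mathsf E(x)\sim(\lambda/\pi)^{1/2}x^{-1}e^{-x^2/(4\lambda)}.$$
Because $\lambda$ is not real, the argument of the right-hand side winds infinitely often. Hence $|\mathsf E(\xi)|>1$ for some $\xi>0$. Fix $\Lambda>1$, $\varepsilon\in(0,1)$ and $0<\eta<1\wedge(\xi/2)$ such that
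$$|\mathsf E(\xi)|-M^2\varepsilon>\Lambda,\qquad\eta(1+M)\|\Gamma_1'\|_{L_1}<\varepsilon.$$

Given $L$, we say that $V$ has a *plateau* $(t,y,r,c)$, where $c\in\mathbb C\setminus\{0\}$, if
$$|V_t-c|\le\varepsilon|c|\ \text{ on }[y-r,y+r],\qquad\int e^{-|x-y|/r}|V_t|^2\,dx\le Lr|c|^2.$$

**Lemma 5.1.** *For every $H\ge1$ there are $L\ge3$ and $R$, depending only on $H$ and the constants above, with the following property. Let $V$ satisfy (5.2) and (5.3), and have a plateau $(t_0,y,r,c)$. Let $t_0<t_1<t_2\le\tau$, and put $\ell=(t_2-t_1)^{1/2}$ and $\mu=b_{t_1}$. Suppose that:*

*(i) $\ell^2/H\le t_1-t_0\le H\ell^2$;*

*(ii) $b\le\mu$ on $[t_0,t_2]$, and $b_t\le\mu-R\ell$ for all $t\in[t_0,t_2]$ at distance at least $\ell^2/R$ from $\{t_1,t_2\}$;*

*(iii) $|\mu-y|\le r/2$, $R\ell\le r$ and $R\ell\,\Xi^2\le|c|^2$.*

*Then $V$ has a plateau $(t_2,\mu+\xi\ell,\eta\ell,c')$ with $|c'|\ge\Lambda|c|$.*

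*Proof.* Rescale so that $t_1=0$, $t_2=1$, $\mu=0$ and $c=1$. Then $r\ge R$ and $\|F_t\|^2\le1/R$. For $R\ge2$, the plateau gives
$$\int e^{-|x|}|V_{t_0}|^2\,dx\le2(1+\varepsilon)^2+Lre^{1-r/2}.$$
This is at most $9$ once $R$ is large in terms of $L$. By (5.3) with $\phi=e^{-|x|/2}$ and Gronwall's lemma,
$$\int e^{-|x|}|V_t|^2\,dx\le L_1,\qquad t\in[t_0,1],\tag{5.4}$$
where $L_1$ depends only on $H$ and $\lambda$. Set $L=3+e^\xi L_1/\eta$. The integral condition for the new plateau then follows from (5.4), as soon as $|c'|\ge1$.

Suppose the lemma fails along a sequence $R\to\infty$. We may assume that $t_0\to-a\in[-H,-1/H]$. Let
$$O=\big((-a,1]\times\mathbb R\big)\setminus\big(\{0,1\}\times(-\infty,0]\big).$$
By (ii), every compact subset of $O$ eventually lies in the region where (5.2) holds. By (5.4) and interior estimates, a subsequence converges locally uniformly in $O$. The interior estimates apply because $\|\partial_x\Gamma_t\|\le Nt^{-3/4}$, so the contribution of $F$ tends to zero locally uniformly.

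The limit $V^\infty$ solves $\partial_tV^\infty=\lambda V^\infty_{xx}$ and satisfies (5.4). So on each of the intervals $(-a,0)$ and $(0,1)$ it evolves by convolution with $\Gamma$. Its initial value at time $-a$ is a weak limit of the $V_{t_0}$, and hence lies within $\varepsilon$ of $1$ on all of $\mathbb R$. Therefore $U=V^\infty_{0-}$ satisfies $|U-1|\le M\varepsilon$.

We now identify $V^\infty_{0+}$.

- On $\{x>0\}$, the limit is continuous across $t=0$.
- On $\{x<0\}$, every member of the sequence vanishes at time $0$. For $\phi\in C_c^\infty(-\infty,0)$, (5.3) and (5.4) give $\|\phi V_t^\infty\|^2\le N_\phi t$.
- By (5.4), no mass can concentrate at $x=0$.

So $V^\infty_t\to U1_{(0,\infty)}$ weakly as $t\downarrow0$, and
$$V^\infty_1=\Gamma_1*(U1_{(0,\infty)})\quad\text{on }(0,\infty).$$
Thus $|V_1^\infty(\xi)|\ge|\mathsf E(\xi)|-M^2\varepsilon>\Lambda$. By the choice of $\eta$, also $|V_1^\infty-V_1^\infty(\xi)|<\varepsilon$ on $[\xi-\eta,\xi+\eta]$. Hence $c'=V_1(\xi)$ gives the required plateau for large $R$, a contradiction. ∎

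### 5.3 Nested excursions

We find infinitely many nested configurations of this kind by a fractal percolation argument. The process $B_t=b_{t/s^2}$ is a standard Brownian motion. Let
$$I_1=[\xi-\eta/2,\,\xi-\eta/4],\qquad I_2=[\xi,\,\xi+\eta/4].$$

For $i=1,2$, consider the first excursion of $B$ below its running maximum whose level $\mu_i$ lies in $I_i$ and whose duration is at least $\delta$. Choose $\delta\in(0,1)$, and then $H$, so that with probability at least $15/16$ both excursions exist and satisfy (i) with $t_0=0$. Condition (i) is invariant under a linear change of time, so these choices do not depend on $s$. Take $L$ and $R$ from Lemma 5.1.

Viewed as excursions of $b$, they have durations $\ell_i^2$, where $\ell_i\ge\sqrt\delta/s$. For a fixed path $B$, we have $\ell_i\to0$ as $s\to\infty$. Call the $i$-th excursion *good* if it exists, satisfies (i) and (ii) with $t_0=0$, and satisfies
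$$R\ell_i\le\eta,\qquad2(\xi+\eta)\ell_i\le\eta/4.$$
Almost surely, up to the end of the excursion, $B$ equals $\mu_i$ only at the two endpoints. So (ii) holds for all large $s$. Consequently, for $s$ sufficiently large, both excursions are good with probability at least $7/8$. Fix such an $s$.

The end $T_i$ of the $i$-th excursion is a stopping time, and goodness is determined at that time. The path
$$t\mapsto(b_{T_i+\ell_i^2t}-\mu_i)/\ell_i$$
is a copy of $b$, independent of the past. Repeat the construction on this path for each good excursion, and continue in the same way. This gives a random tree in which each vertex has at most two children.

Good excursions have $\ell_i\le1/8$. So the whole tree involves only levels below $2(\xi+\eta)$. In particular, the descendants of the first excursion involve only levels below $\mu_1+\eta/4\le\xi$, and are determined before $T_2$.

Let $q_k$ be the probability that the tree has no branch of length $k$. The strong Markov property, applied at $T_2$ and then at $T_1$, gives
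$$q_0=0,\qquad q_{k+1}\le\tfrac18+q_k^2 .$$
Hence $q_k\le1/4$ for all $k$. By König's lemma, there is an infinite branch with probability at least $3/4$.

### 5.4 Conclusion

Let $\mathcal E(\ell_0)$ be the event that the tree of the path $t\mapsto b_{\ell_0^2t}/\ell_0$ has an infinite branch. Suppose that $c=e^*\psi(x_0)\ne0$. For small $\ell_0$, the function $V$ has the plateau $(0,\xi\ell_0,\eta\ell_0,c)$. Consider the event
$$\mathcal E(\ell_0)\cap\{R\ell_0\Xi^2\le|c|^2\}\cap\{(H+1)\ell_0^2<\tau\}.\tag{5.5}$$

On this event, Lemma 5.1 applies successively along the branch. Return to the original scale, and let $t_j$ be the end time of the $j$-th excursion of the branch and $\ell_j^2$ its duration. Then $t_j\uparrow t_*\in(0,\tau)$, and
$$(\sqrt\delta/s)^j\ell_0\le\ell_j\le8^{-j}\ell_0,\qquad|e^*u_{t_j}(0,\xi\ell_j)|\ge\Lambda^j|c|.$$
This is the asserted blow-up, for any $\theta<\log\Lambda/\log(s/\sqrt\delta)$.

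For (b), note that $\mathcal E(\ell_0)$ is determined by $b$ up to its hitting time of $2(\xi+\eta)\ell_0$. Each of these events has probability at least $3/4$. By Blumenthal's zero-one law, infinitely many of the $\mathcal E(2^{-k})$ occur almost surely. The other two conditions in (5.5) hold for all small $\ell_0$.

For (a), take $\psi$ as above and supported in the coordinate patch. Multiply it by $\vartheta(x_d/\ell_0)$, where $\vartheta$ is smooth, takes values in $[0,1]$, vanishes near $0$ and equals $1$ on $[\xi/2,\infty)$. The new initial condition lies in $C_c^\infty(G)$ and has the same plateau. Its derivatives along tangent fields are bounded uniformly in $\ell_0$, and so is $\mathbb E\,\Xi^2$. Thus (5.5) has probability at least $1/2$ for small $\ell_0$. ∎

## 6 Proof of Theorem 2.6

The pressure obstructs the local estimates of Section 4, so we localise solution operators instead. We first study
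$$du=\Pi D_i(a^{ij}D_ju+F^i)\,dt+\Pi(\sigma^{ik}D_iu+g^k)\,dW^k,\qquad u_0=0,\tag{6.1}$$
with scalar coefficients $a^{ij}$.

Call $(p,\gamma)$ *admissible* if either $p\ge2$ and $\gamma=p-2$, or $(p,\gamma)=(p_*,p_*-d-6)$. Here $p_*$ is given by Lemma 3.1 for $\beta=d+6$, with $K$ replaced by $1+K^2$.

### 6.1 The half space

The following reduction to scalar equations is a weak form of Ukai's transformation [Uka87].

**Lemma 6.1.** *Let $a$ and $\sigma$ be constant, let $-1<\gamma<p-1$, and suppose that (3.2) holds. Then the solution of (6.1) in $\mathbb R^d_+$ satisfies $\|\nabla u\|_{p,\gamma}\le N\|h\|_{p,\gamma}$.*

*Proof.* Extend all functions by zero. Let $R'=(R_1,\dots,R_{d-1})=\nabla'|\nabla'|^{-1}$ be the tangential Riesz transforms. For scalar $\varphi$ and $j,l<d$, define
$$\Theta\varphi=(R'\varphi,\varphi)-\nabla(D_d+|\nabla'|)^{-1}\varphi,\qquad\Theta_{jl}\varphi=e_jR_l\varphi-e_lR_j\varphi.$$
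These fields are divergence-free, since $\Delta=(D_d-|\nabla'|)(D_d+|\nabla'|)$.

The operators commute with derivatives. They are combinations of tangential and ordinary Riesz transforms, so they and their adjoints are bounded on $L_p(\mathbb R^d,|x_d|^\gamma dx)$. They preserve support in $\{x_d\ge0\}$, because $(D_d+|\nabla'|)^{-1}$ has kernel $e^{-x_d|\xi'|}1_{x_d>0}$. Hence they map $H_0^1(\mathbb R^d_+)$ into $\mathbb V$.

Test (6.1) with these fields. We find that
$$v=\Theta^*u=u^d-R'\cdot u',\qquad v_{jl}=\Theta_{jl}^*u=R_ju^l-R_lu^j$$
solve (3.1), with data $\Theta^*h$ and $\Theta_{jl}^*h$. They have zero boundary values, since $R'$ acts only in $x'$. So (3.2) bounds their gradients. Finally, $\operatorname{div}u=0$ gives
$$u^d=|\nabla'|(D_d+|\nabla'|)^{-1}v,\qquad u^l=-\sum_jR_jv_{jl}-R_l(u^d-v),$$
and the operators appearing here are bounded as well. ∎

### 6.2 The Stokes operator

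Let $1<p<\infty$ and $-1<\gamma<p-1$. By [Frö00, Frö07], $\Pi$ is bounded on $L_{p,\gamma}(G)$. Moreover, the Stokes operator $\mathsf A$ is invertible and R-sectorial of angle less than $\pi/2$ on $X=\Pi L_{p,\gamma}$, with domain in $W^2_{p,\gamma}$.

Each such $X$ is a complex interpolation space between $\Pi L_2$ and another space of this family. By [KKW06, Cor. 7.8], a bounded $H^\infty$-calculus at one endpoint and R-sectoriality at the other give a bounded $H^\infty$-calculus in between. So $\mathsf A$ has such a calculus on $X$, of angle less than $\pi/2$.

Consequently $X_{1/2}:=D(\mathsf A^{1/2})=[X,D(\mathsf A)]_{1/2}$ embeds in $W^1_{p,\gamma}$, and its elements have zero trace. By Hardy's inequality, its norm controls both $\nabla v$ and $v/\rho$ in $L_{p,\gamma}$. By duality, $\mathsf A^{-1/2}\Pi D_i$ is bounded on $L_{p,\gamma}$.

Let $p>2$, and let $u$ solve (6.1) with $a=I$ and $\sigma=0$. Deterministic maximal regularity and its stochastic counterpart [NVW12, Thms 1.1, 1.2] bound the $L_p(\Omega)$ norm of $u$ by $N\|h\|_{p,\gamma}$ in each of the spaces
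$$L_p(\mathbb R_+;X_{1/2}),\qquad C_b\big(\mathbb R_+;(X,X_{1/2})_{1-2/p,p}\big),\qquad C^{\vartheta-1/p}\big(\mathbb R_+;D(\mathsf A^{1/2-\vartheta})\big),\tag{6.2}$$
where $1/p<\vartheta<1/2$. For $(p,\gamma)=(2,0)$ we use the energy estimate instead.

Now add a damping term $-\mu u\,dt$, $\mu\ge1$, to this standard problem. Write $\mathcal Kh=\nabla u$ on $G$, and $\mathcal K_+h=\nabla u$ on $\mathbb R^d_+$.

Estimates of the form $\|\nabla u\|_{p,\gamma}\le N\|h\|_{p,\gamma}$ survive damping with the same constant. To see this, apply them to $e^{\mu t}u$ on $[0,t]$, and integrate their $p$-th powers against $e^{-p\mu t}dt$. So by (6.2) and Lemma 6.1, $\mathcal K$ and $\mathcal K_+$ are bounded on $\mathbb L_{p,\gamma}$, uniformly in $\mu$.

On $G$, the bound $\|e^{-t\mathsf A}\Pi D_i\|\le Nt^{-1/2}$ and the Young and BDG inequalities also give
$$\|u\|_{p,\gamma}\le N\mu^{-1/2}\|h\|_{p,\gamma}.\tag{6.3}$$

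### 6.3 Localisation

Fix $x_0\in\bar G$. After a rotation, let $\Phi(x)=(x',x_d-\varphi(x'))$, with $\nabla\varphi(x_0')=0$, flatten the boundary near $x_0$. If $x_0\in G$, let $\Phi$ be a translation that takes $x_0$ to height $\rho(x_0)$. Put $Jf=f\circ\Phi^{-1}$. On small balls around $x_0$, the map $J$ changes weighted norms by a bounded factor.

**Lemma 6.2.** *Let $(p,\gamma)$ be admissible, and let $\chi\in C_c^\infty(B_{2r}(x_0))$ with $|\chi|\le1$. In the operator norm of $\mathbb L_{p,\gamma}$,*
$$\limsup_{\mu\to\infty}\|J\chi\mathcal K-\mathcal K_+J\chi\|\le\varepsilon(r),\qquad\lim_{\mu\to\infty}\|\chi\mathcal K-\mathcal K\chi\|=0,$$
*where $\varepsilon(r)$ does not depend on $\chi$ and tends to zero with $r$.*

*Proof.* If $p>2$, then $\mathbb L_{p,\gamma}$ is an interpolation space between $\mathbb L_2$ and some $\mathbb L_{p_1,\gamma_1}$ on which the operators are uniformly bounded. So it suffices to treat $\mathbb L_2$.

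We prove the first claim. The second follows in the same way, with $\Phi=\mathrm{id}$ and $G$ in place of $\mathbb R^d_+$. Let $\omega$ be the supremum of $|\nabla\varphi|$ on $B_{Nr}(x_0)$; for the second claim, $\omega=0$.

*Step 1: resolvents.* For $\operatorname{Re}\lambda=\mu$, let $u=\mathcal R(\lambda)h\in\mathbb V$ solve
$$\lambda(u,\phi)+(\nabla u,\nabla\phi)=(g,\phi)-(F,\nabla\phi),\qquad\phi\in\mathbb V,$$
and define $\mathcal R_+$ similarly on $\mathbb R^d_+$. With $\mathfrak m=\|F\|+|\lambda|^{-1/2}\|g\|$, we have $|\lambda|^{1/2}\|u\|+\|\nabla u\|\le N\mathfrak m$. Put
$$\mathsf D(\lambda)=J\chi\nabla\mathcal R(\lambda)-\nabla\mathcal R_+(\lambda)J\chi.$$
We claim that
$$\|\mathsf D(\lambda)h\|\le\delta\,\mathfrak m,\qquad\text{where }\delta=N\omega+o(1)\text{ as }\mu\to\infty.\tag{6.4}$$

The map $\tilde Ju=J(\nabla\Phi\,u)$ preserves divergence-free fields. Let $\mathcal B$ be Bogovskii's right inverse of the divergence, on a Lipschitz subdomain of $G\cap B_{Nr}(x_0)$ that contains $G\cap B_{2r}(x_0)$. Define
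$$\mathcal Tu=\tilde J\big(\chi u-\mathcal B(\nabla\chi\cdot u)\big),\qquad\mathcal S\phi=\chi\tilde J^{-1}\phi-\mathcal B(\nabla\chi\cdot\tilde J^{-1}\phi).$$
These operators map $\mathbb V(G)$ to $\mathbb V(\mathbb R^d_+)$ and back.

The operator $\mathcal B$ maps $L_2$ to $H^1_0$. So on $L_2$, each of $\mathcal T$ and $\mathcal S^*$ is the sum of $J\chi$, an operator of norm at most $N\omega$, and a compact operator. Moreover,
$$\|\nabla\mathcal Tu-J\chi\nabla u\|\le N\omega\|\nabla u\|+N_\chi\|u\|,$$
and the analogous bound holds for $\nabla\mathcal S\phi-\chi J^{-1}\nabla\phi$.

Let $w=\mathcal Tu-\mathcal R_+(\lambda)J\chi h$. Testing the equation for $u$ with $\mathcal S\phi$, we get
$$
\begin{aligned}
\lambda(w,\phi)+(\nabla w,\nabla\phi)={}&\big((\mathcal T-\mathcal S^*)\lambda u+(\mathcal S^*-J\chi)g,\phi\big)\\
&+(\nabla\mathcal Tu,\nabla\phi)-(\nabla u,\nabla\mathcal S\phi)+(J\chi F,\nabla\phi)-(F,\nabla\mathcal S\phi).
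\end{aligned}
$$
The right-hand side equals $(C_1\lambda u+C_2g,\phi)$, with fixed compact operators $C_1,C_2$, up to an error of at most
$$(N\omega+N_\chi|\lambda|^{-1/2})\,\mathfrak m\,\big(|\lambda|^{1/2}\|\phi\|+\|\nabla\phi\|\big).$$
By the spectral theorem, $|\lambda|^{1/2}\nabla\mathcal R_+(\lambda)\to0$ strongly on $L_2$ as $\mu\to\infty$. The convergence is in norm after composition with a compact operator. Since $\|\lambda u\|+\|g\|\le N|\lambda|^{1/2}\mathfrak m$, this proves (6.4).

By Plancherel's theorem in time, (6.4) handles the term $F$.

*Step 2: the stochastic term.* By Itô's isometry and Plancherel's theorem, it suffices to show that, for large $\mu$ and deterministic $g\in L_2$,
$$\int_{\mathbb R}\|\mathsf D(\mu+it)g\|^2\,dt\le N\delta\|g\|^2.\tag{6.5}$$
Extend $g$ by zero and split it in frequency as $\sum_{j\ge0}g_j$. Here $g_0$ has $|\xi|<\sqrt\mu$, and $g_j$ has $2^{j-1}\le|\xi|/\sqrt\mu<2^j$. We claim that if $4^k\mu\le|\lambda|<4^{k+1}\mu$ and $\mu$ is large in terms of $\chi$, then
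$$|\lambda|^{1/2}\|\mathsf D(\lambda)g_j\|\le N2^{-|j-k|/4}\|g_j\|.\tag{6.6}$$

For $j>k$, write $g_j$ as the divergence of a function of norm at most $N2^{-j}\mu^{-1/2}\|g_j\|$, and use the resolvent bound. The field $J\chi g_j$ is treated in the same way, up to a lower order term.

For $j\le k$, normalise $\|g_j\|=1$, and let $f$ be $\Pi g_j$ or $\Pi J\chi g_j$. Since $\Pi$ is bounded on $H^1$, we have $\|f\|_{H^1}\le N2^j\sqrt\mu$. The corresponding resolvent solution satisfies $\|u\|_{H^2}\le N$ and $\|\nabla u\|\le N|\lambda|^{-1/2}$. Test $\lambda u+\mathsf Au=f$ with $\mathsf Au$, integrate by parts and use the trace inequality:
$$|\lambda|\|\nabla u\|^2\le|(f,\Delta u)|\le\|\nabla f\|\|\nabla u\|+N\big(\|f\|\,\|f\|_{H^1}\|\nabla u\|\,\|u\|_{H^2}\big)^{1/2}\le N2^{(j-k)/2}.$$
This proves (6.6).

The geometric mean of (6.4) and (6.6) gives $|\lambda|^{1/2}\|\mathsf D(\lambda)g_j\|\le N\delta^{1/2}2^{-|j-k|/8}\|g_j\|$. Each range $4^k\mu\le|\lambda|<4^{k+1}\mu$ has measure at most $8$ with respect to $dt/|\lambda|$. Young's inequality for sequences now gives (6.5). ∎

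### 6.4 The linear estimate

Let $\mathcal Uh$ be the solution of (2.1) with zero initial data, with the term $-u^iu$ replaced by $F^i$, and with $\Pi g^kdW^k$ added. The variational theory applies to this equation, with coercivity constant $2\kappa$.

**Proposition 6.3.** *Let $(p,\gamma)$ be admissible and let $h\in\mathbb L_2\cap\mathbb L_{p,\gamma}$. Then $\mathcal Uh$ obeys the bounds (6.2) on $[0,T]$.*

*Proof.* Set $a=\kappa I+\frac12\sigma\sigma^*$. For matrix fields $z=(z_j)$, let
$$\mathsf Mz=\big((a^{ij}-\delta^{ij})z_j,\ \sigma^{ik}z_i\big).$$
With damping, (6.1) amounts to $(I-\mathcal K\mathsf M)\nabla u=\mathcal Kh$. We claim that, for large $\mu$ and all $\theta\in[0,1]$,
$$\|z\|_{p,\gamma}\le N\|z-\theta\mathcal K\mathsf Mz\|_{p,\gamma},\qquad z\in\mathbb L_2\cap\mathbb L_{p,\gamma}.\tag{6.7}$$

First take $\mathcal K_+$ and the constant $\mathsf M_0=\mathsf M(x_0)$, and put $e=z-\theta\mathcal K_+\mathsf M_0z$. Then $z-e$ is the gradient of the solution of the damped problem (6.1) with coefficients $I+\theta(a(x_0)-I)$ and $\theta\sigma(x_0)$, and data $\theta\mathsf M_0e$. So (6.7) holds in this case by Lemma 6.1.

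On $G$, put $e=z-\theta\mathcal K\mathsf Mz$. Let $\eta\in C_c^\infty(B_r(x_0))$, and let $\chi$ be as in Lemma 6.2 with $\chi=1$ on $B_r(x_0)$. Then
$$
\begin{aligned}
(I-\theta\mathcal K_+\mathsf M_0)J\eta z=J\eta e+\theta\big[&J\chi(\eta\mathcal K-\mathcal K\eta)\mathsf Mz+(J\chi\mathcal K-\mathcal K_+J\chi)\eta\mathsf Mz\\
&+\mathcal K_+J\eta(\mathsf M-\mathsf M_0)z\big].
\end{aligned}
$$
If $r=r(x_0)$ is small and $\mu$ is large, the last two terms are small multiples of $\|\eta z\|_{p,\gamma}$ and can be absorbed. Thus
$$\|\eta z\|_{p,\gamma}\le N\|e\|_{p,\gamma}+o(1)\|z\|_{p,\gamma}\qquad\text{as }\mu\to\infty.$$
Summing over a finite partition of unity gives (6.7). The estimate also holds for the pair $(2,0)$. By the method of continuity, $I-\mathcal K\mathsf M$ is therefore invertible on $\mathbb L_2\cap\mathbb L_{p,\gamma}$, with bounds in each norm that are uniform for large $\mu$.

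The equation for $\mathcal Uh$ differs from (6.1) by the flux $-\frac12\sigma^{ik}(I-\Pi)(\sigma^{jk}D_ju)$. For a smooth vector field $Z$ and $u\in\mathbb V$, the field $D_j(Z^ju-u^jZ)$ is the divergence of an antisymmetric tensor in $H^1_0$. It is therefore fixed by $\Pi$, and
$$(I-\Pi)(Z^jD_ju)=(I-\Pi)(u^jD_jZ-u\operatorname{div}Z).$$
Approximating $\sigma$ uniformly by finitely many smooth fields, we get, for every $\varepsilon>0$,
$$\|(I-\Pi)(\sigma^jD_ju)\|_{p,\gamma}\le\varepsilon\|\nabla u\|_{p,\gamma}+N_\varepsilon\|u\|_{p,\gamma}.$$
By (6.3), this term is a small perturbation for large $\mu$, and a Neumann series solves the full damped equation.

Remove the damping on $[0,T]$. By uniqueness the resulting solution is $\mathcal Uh$. It solves the standard Stokes problem with data of norm at most $N\|h\|_{p,\gamma}$, so (6.2) applies. ∎

We record three consequences for $u=\mathcal Uh$. For $2\le p<d+2$, define $p^*$ by $1/p^*=1/p-1/(d+2)$. Then
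$$\mathbb E\|u\|^p_{L_{p(d+2)/d}(Q_T)}\le N\|h\|^p_{p,p-2},\qquad p\ge2,\tag{6.8}$$
$$\mathbb E\|\rho^{1-2/p}u\|^p_{L_{p^*}(Q_T)}\le N\|h\|^p_{p,p-2},\qquad2\le p<d+2,\tag{6.9}$$
$$\mathbb E\|u\|^{p}_{C^{1/p}([0,T]\times\bar G)}\le N\|h\|^p_{p,p-d-6},\qquad p=p_*.\tag{6.10}$$

For $p=2$, the first two are the usual parabolic embedding. Let $p>2$ and $\gamma=p-2$.

To prove (6.8), note that the trace space in (6.2) embeds in $(L_{p,p-2},L_{p,-2})_{1-2/p,p}=L_p$. Also,
$$\int|u|^{p-2}|\nabla u|^2\le\Big(\int|u|^p\rho^{-2}\Big)^{1-2/p}\Big(\int|\nabla u|^p\rho^{p-2}\Big)^{2/p}.$$
So $|u|^{p/2}\in L_\infty(0,T;L_2)\cap L_2(0,T;H^1_0)\subset L_{2(d+2)/d}(Q_T)$.

To prove (6.9), note that multiplication by $\rho^{1-2/p}$ maps $X$ to $L_p(\mathbb R^d)$ and $X_{1/2}$ to $W^1_p(\mathbb R^d)$. It therefore maps the trace space into $B^{1-2/p}_{p,p}\subset L_q$, where $q=pd/(d+2-p)$. Now apply the Gagliardo–Nirenberg inequality
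$$\int|w|^{p^*}\le N\Big(\int|\nabla w|^p\Big)\Big(\int|w|^q\Big)^{p/d}$$
to $w=\rho^{1-2/p}u$.

For (6.10), let $p=p_*$ and $\gamma=p-d-6$. By Hölder's inequality, the mean of $|f|$ over $B_r(x)\cap G$ is at most $Nr^{-(d+\gamma)/p}\|f\|_{L_{p,\gamma}}$, and $(d+\gamma)/p=1-6/p$. Morrey's argument gives
$$\|v\|_{C^{1/p}(\bar G)}\le N\|v\|_X^{5/p}\|v\|_{X_{1/2}}^{1-5/p}.$$
Hence $D(\mathsf A^{1/2-2/p})\subset C^{1/p}(\bar G)$, and we take $\vartheta=2/p$ in (6.2). In particular, $u$ vanishes on the boundary at all times.

### 6.5 The nonlinear term

**Lemma 6.4.** *Let $B$ be a predictable vector field with $\|B\|_{L_{d+2}(Q_T)}\le R$ almost surely. Let $2\le p<d+2$ and $h\in\mathbb L_2\cap\mathbb L_{p,p-2}$. Then the equation*
$$u=\mathcal U(F+B\otimes u,\,g)$$
*has a unique solution. It satisfies (6.8) and (6.9), with $N$ depending also on $R$.*

*Proof.* Let $[u]_t=\|\rho^{1-2/p}u\|_{L_{p^*}(Q_t)}$. Choose stopping times $0=\tau_0\le\dots\le\tau_k=T$, with $k$ depending only on $R$ and $\varepsilon$, such that the $L_{d+2}$ norm of $B$ on each $(\tau_j,\tau_{j+1})\times G$ is at most $\varepsilon$.

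Apply (6.9) to the data cut off at $\tau_{j+1}$, and use Hölder's inequality:
$$\mathbb E[u]^p_{\tau_{j+1}}\le N\|h\|_{p,p-2}^p+NR^p\,\mathbb E[u]^p_{\tau_j}+N\varepsilon^p\,\mathbb E[u]^p_{\tau_{j+1}}.$$
For small $\varepsilon$, induction gives an a priori bound. It holds uniformly for $\theta B$ with $\theta\in[0,1]$, and for the exponent $2$ as well as $p$.

The method of continuity gives a solution for which both norms are finite. Then $B\otimes u\in\mathbb L_{p,p-2}$, so (6.8) applies too. The case $p=2$ gives uniqueness, also up to stopping times. ∎

*Proof of Theorem 2.6.* Let $\zeta(t)$ be smooth and vanish near $0$. Up to time $\tau$, the process $\zeta u$ solves the linear equation with zero initial data, $g=0$, and
$$F=-u\otimes\zeta u+\mathcal G(\zeta'u).$$
Here $\mathcal Gf$ is the gradient of the Newtonian potential of $f1_G$, so that $\operatorname{div}\mathcal Gf=f$. It is dominated by the maximal function of $f$, and is therefore bounded on $L_{p,\gamma}$.

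We say that a property holds *locally* if, almost surely, it holds on $(T_0,\tau)\times G$ for every $T_0>0$. By stopping when the relevant norms reach a given level, we may apply the preceding estimates to data that are finite only almost surely. Note that $u\otimes u\in L_2(Q_\tau)$, since $d+2\ge4$.

Suppose that $\rho^{1-2/q}u\in L_q$ locally, for some $q\in[2,d+2)$. Lemma 6.4 with $B=-u$ gives, locally,
$$\rho^{1-2/q}u\in L_{q^*},\qquad u\in L_{q(d+2)/d}.$$
The hypothesis is true for $q=2$, and it passes from $q$ to every exponent in $[q,q^*]$. So the conclusion holds for all $q<d+2$. Thus, locally, $\rho^{d/(d+2)}u\in L_r$ for all $r<\infty$, and $u\in L_l$ for some $l>d+2$.

If $u\in L_l$ locally and $d+2\le q<l$, it follows that $\rho^{1-2/q}|u|^2\in L_q$ locally. Treating all of $F$ as a free term, (6.8) gives $u\in L_{q(d+2)/d}$ locally. By iteration, $u\in L_l$ locally for every $l<\infty$.

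Finally, $p_*-d-6\ge0$, so (6.10) applies. This proves the theorem with $\alpha=1/p_*$. ∎

**Remark 6.5.** Solutions as in Theorem 2.6 exist in every dimension. Let $\psi\in C_c^\infty(G)$ be divergence-free. Replace $u\otimes u$ by a globally Lipschitz function that agrees with it for $|u|\le1+\sup|\psi|$. By (6.3) and the proof of Proposition 6.3, the equation for $e^{-\mu t}(u-\psi)$ is a contraction in $\mathbb L_2\cap\mathbb L_{p_*,p_*-d-6}$ for large $\mu$. By (6.10) its solution is continuous on $[0,T]\times\bar G$, so $u$ solves (2.1) up to a positive stopping time.
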